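\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\tQ}{\widetilde{Q}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\exc}{ex}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Relative traces and boundary regularity]{Relative traces and the regularity of planar drums and obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Dirichlet Laplacian on a finitely connected domain in $\R^2$, bounded or exterior, and ask what its spectrum says about the regularity of the boundary when none is assumed. We write the remainder in Kac's three-term formula as a relative trace and bound it from below by the mean difference between arcs and chords of the boundary. For Jordan curves the two quantities are comparable as soon as one of them tends to zero. This gives a necessary and sufficient condition for Kac's formula. It also shows that the spectrum decides whether a Jordan curve is of Weil--Petersson class and whether it has square integrable curvature. Using a relative determinant of boundary layer operators we then prove that the Krein spectral shift function of an obstacle bounded by Jordan curves decides whether the obstacle is smooth.
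\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be a connected open set with compact boundary, and let $p_\Omega$ be the heat kernel of the positive Dirichlet Laplacian $\Delta_\Omega$. We study the function
\[
Z_\Omega(t)=\int_\Omega\Big(p_\Omega(t,z,z)-\frac1{4\pi t}\Big)dz .
\]
For bounded $\Omega$ it equals $\Tr e^{-t\Delta_\Omega}-|\Omega|/4\pi t$, and by Weyl's law it depends only on the spectrum. If the boundary is smooth, with length $L$ and curvature $k$, then
\begin{equation}\label{kac}
Z_\Omega(t)=-\frac{L}{8\sqrt{\pi t}}+\frac\chi6+\frac{\sqrt t}{256\sqrt\pi}\int_{\partial\Omega}k^2\,ds+O(t),\qquad t\to0,
\end{equation}
where $\chi$ is the Euler characteristic defined below. The constant term was predicted by Kac \cite{Ka} and established by McKean and Singer \cite{MS}. For the next one see \cite{SW}.

This expansion underlies the compactness theorems of Melrose \cite{Me}, Osgood, Phillips and Sarnak \cite{OPS}, and Hassell and Zelditch \cite{HZ}; see also the survey \cite{DH}. All of these take the boundary to be smooth. It is natural to ask whether regularity can itself be heard. A corner of a polygon raises the constant term \cite{BS}. Lu and Rowlett \cite{LR} and Nursultanov, Rowlett and Sher \cite{NRS} showed that corners are audible among piecewise smooth domains of fixed topology (see also \cite{Uc}). For Lipschitz domains Brown \cite{Br} obtained the first term of \eqref{kac}. To our knowledge the inverse question has been open outside the piecewise smooth class, even for Lipschitz or $C^1$ domains. Its analogue for bounded compactly supported potentials was settled by Smith and Zworski \cite{SZ}: the heat trace has a complete expansion of the usual form precisely when the potential is smooth.

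Our approach comes from the relative trace formula of Hanisch, Strohmaier and Waters \cite{HSW}, recently extended to other boundary conditions in \cite{HS}. They subtract from a trace the contributions of the separate obstacles. The local terms cancel, and what remains is governed by a determinant $\det(Q\tQ^{-1})$ of single layer operators. We apply this idea to a single boundary curve, whose local terms may not even be defined.

\subsection{Setting}
Put $E=\R^2\setminus\Omega$. We call $\Omega$ \emph{admissible} if $E$ is non-empty and has finitely many components, none of which is a point. If $h$ of them are bounded we set $\chi=1-h$ for bounded $\Omega$ and $\chi=-h$ otherwise. We say $\Omega$ is of \emph{Jordan type} if its boundary is a finite union of disjoint Jordan curves. These curves need not be rectifiable.

Given finitely many closed unit speed curves $\gamma_j:\R/L_j\mathbb Z\to\R^2$ we drop the index $j$, and integrals over $s$ and sums over frequencies $\xi$ run over all the curves. Fourier coefficients are normalised by $\sum|\hat f(\xi)|^2=\int|f|^2ds$. The \emph{arc--chord defect} is
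\[
\calE(r)=\frac1{r^2}\int\big(r-|\gamma(s+r)-\gamma(s)|\big)\,ds .
\]
Since $\int(r^2-|\gamma(s+r)-\gamma(s)|^2)ds=r^2\sum(1-\sinc^2(r\xi/2))|\widehat{\gamma'}(\xi)|^2$, with $\sinc y=\sin y/y$, we have up to absolute constants
\begin{equation}\label{fourier}
\calE(r)\asymp\frac1r\sum_\xi\min(r^2\xi^2,1)\,|\widehat{\gamma'}(\xi)|^2 .
\end{equation}
In particular $\calE(Mr)\le C\max(M,M^{-1})\calE(r)$, and $\calE(r)/r$ is bounded away from zero as $r\to0$. Once a length $L$ is specified, the remainder in Kac's formula is
\[
D(t)=Z_\Omega(t)+\frac{L}{8\sqrt{\pi t}}-\frac\chi6 .
\]

\subsection{Main results}
The first result requires no regularity at all.

\begin{theorem}\label{lower}
Let $\Omega$ be admissible. The limit $L=-\lim_{t\to0}8\sqrt{\pi t}\,Z_\Omega(t)$ exists in $(0,\infty]$. If it is finite, then $\partial\Omega$ is the union of closed unit speed curves $\gamma_j$ of total length $L$, one for each component of $E$, and
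\[
D(t)\ge c\,\calE(\sqrt t)
\]
for all sufficiently small $t$, with an absolute constant $c>0$. If $\Omega$ is of Jordan type, then $L$ is the length of the boundary and the $\gamma_j$ are its arclength parametrisations.
\end{theorem}

\begin{theorem}\label{twosided}
Let $\Omega$ be of Jordan type. If $L<\infty$ and $\calE(r)\to0$, then $D(t)\asymp\calE(\sqrt t)$ for small $t$. Consequently, writing $D_a(t)=Z_\Omega(t)-at^{-1/2}-\chi/6$, there exists $a\in\R$ with
\begin{enumerate}
\item $D_a(t)=o(1)$ if and only if $L<\infty$ and $\calE(r)\to0$;
\item $\int_0^1|D_a(t)|\,dt/t<\infty$ if and only if $L<\infty$ and $\gamma\in H^{3/2}$;
\item $D_a(t)=O(\sqrt t)$ if and only if $L<\infty$ and $k\in L^2$.
\end{enumerate}
\end{theorem}

Bishop \cite{Bi} proved that a Jordan curve is of Weil--Petersson class if and only if it is chord-arc and its arclength parametrisation lies in $H^{3/2}$. The chord-arc property is automatic in (2), by \eqref{chordarc} below. Thus the Mellin integral defining the $\zeta$-regularised determinant converges absolutely exactly for Weil--Petersson curves. For smooth curves the link between determinants and this class is due to Wang \cite{Wa}.

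The next order is governed by the Besov space $B^{1/2}_{2,\infty}$ of all $k\in L^2$ with $\|k(\cdot+u)-k\|_{L^2}^2=O(|u|)$.

\begin{theorem}\label{besov}
Let $\Omega$ be of Jordan type. If $L<\infty$ and $k\in L^2$, then $D(t)\sim\frac{\sqrt t}{256\sqrt\pi}\int k^2ds$. An expansion $Z_\Omega(t)=at^{-1/2}+\chi/6+a'\sqrt t+O(t)$ holds if and only if $L<\infty$ and $k\in B^{1/2}_{2,\infty}$.
\end{theorem}

Finally let $\Sigma$ be a finite union of disjoint Jordan curves, for example the boundary of an obstacle. As in \cite{HSW}, let $\Delta$ be the Laplacian in the whole plane with Dirichlet conditions on $\Sigma$, and $\Delta_0$ the free Laplacian. The difference of their semigroups is trace-class \cite{St}, and the Krein spectral shift function determines
\[
Z_\Sigma(t)=\Tr\big(e^{-t\Delta}-e^{-t\Delta_0}\big)=\sum_iZ_{\Omega_i}(t)-\frac{|\Sigma|}{4\pi t}.
\]
Here the $\Omega_i$ are the components of $\R^2\setminus\Sigma$, and $|\Sigma|$ is the area of $\Sigma$.

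\begin{theorem}\label{smooth}
Let $m\ge0$ be an integer. An expansion
\[
Z_\Sigma(t)=\sum_{j=0}^mc_jt^{j-\frac12}+O(t^{m+\frac12})
\]
holds if and only if $\Sigma$ is rectifiable and $k\in H^m$.
\end{theorem}

We use two relative traces. In the first, each Brownian loop is compared with the separate pieces of $E$ met by its convex hull. This expresses $D(t)$, up to an exponentially small term, as the mean of a non-negative integer. Counting components with the kinematic formula goes back to the containment arguments of Hadwiger and Santal\'o \cite{Sa}, and hulls of Brownian bridges were used in spectral problems by Goldman \cite{Go}. In the second we take the determinant of \cite{HSW}, with $\tQ$ now the single layer operator of the straightened boundary. Exner and Ichinose \cite{EI} used this comparison operator to study bound states, and boundary expansions of traces originate with Balian and Bloch \cite{BB}. The induction in Theorem \ref{smooth}, driven by the sign of a quadratic term, follows the scheme of \cite{SZ}.

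\subsection{Applications to inverse problems}

\begin{corollary}\label{drum}
Let $\Omega_0$ be a bounded smooth domain with $h$ holes. Let $\Omega$ be a bounded admissible domain with at most $h$ holes and the same Dirichlet spectrum. Then $\Omega$ has exactly $h$ holes, and $\partial\Omega$ is a union of $h+1$ closed unit speed curves with square integrable curvature. If $\Omega$ is of Jordan type then $k\in B^{1/2}_{2,\infty}$, so that $\partial\Omega$ is $C^{1,\alpha}$ for every $\alpha<1$.
\end{corollary}

\begin{corollary}\label{obstacle}
Suppose two obstacles bounded by finitely many disjoint Jordan curves have the same Krein spectral shift function. If one of them is smooth then so is the other.
\end{corollary}

Corollary \ref{drum} applies to every bounded simply connected $\Omega$. The restriction on the holes is needed for the method, since holes and corners change the constant term in opposite directions. No such restriction appears in Corollary \ref{obstacle}. The stadium satisfies the condition of Theorem \ref{besov} without being $C^2$, so the expansion \eqref{kac} yields no further regularity. We do not decide whether the interior spectrum alone detects $C^\infty$ smoothness.

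\section{Brownian loops}

We write $\rho=\sqrt t$. Let $\omega$ be the planar Brownian bridge of duration $t$ from $0$ to $0$, with generator $\nabla^2$. We identify it with its range. Its convex hull $H$ has perimeter $L_H$, area $|H|$ and diameter $R$.

The support function $f$ of $H$ satisfies $\mathbb P(f>y)=e^{-y^2/t}$ in each direction, so $R/\rho$ has Gaussian tails. The angular derivative $f'$ is the transversal coordinate of the bridge at the time of the maximum. That time is uniform on $[0,t]$, and hence $\Ex f'^2=t/3$. Cauchy's formulae $L_H=\int f$ and $|H|=\frac12\int(f^2-f'^2)$ now give the known values (see \cite{Go,RMC})
\begin{equation}\label{means}
\Ex L_H=\pi\sqrt{\pi t},\qquad \Ex|H|=\frac{2\pi t}3 .
\end{equation}

Let $dg$ be the product of Lebesgue measure on translations and the uniform probability measure on rotations, and let $e(\cdot)$ denote the Euler characteristic of a compact set. For a compact domain $A$ with smooth or polygonal boundary and an arc $\Gamma$, the formulae of Blaschke and Poincar\'e \cite{Sa,Fe} state
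\begin{equation}\label{kinematic}
\int e(A\cap gH)\,dg=|A|+\frac{L_AL_H}{2\pi}+e(A)|H|,\qquad
\int\#(\Gamma\cap g\partial H)\,dg=\frac{2|\Gamma|L_H}{\pi}.
\end{equation}
Crofton's formula reads $\int n(\ell)\,d\ell=2|\Gamma|$, where $n(\ell)=\#(\Gamma\cap\ell)$ and $\ell$ runs over lines. A generic line meets the chord of $\Gamma$ exactly when $n(\ell)$ is odd. Writing $\exc\Gamma$ for the length of $\Gamma$ minus that of its chord, we obtain
\begin{equation}\label{crofton}
\exc\Gamma\le\int(n(\ell)-1)_+\,d\ell\le\int_{n(\ell)\ge2}n(\ell)\,d\ell\le3\exc\Gamma .
\end{equation}
If $g$ is described by the image $y$ of a point and the image $\ell$ of an oriented line through that point, then $dg=dy\,d\ell/2\pi$, where $dy$ is length on $\ell$.

Now let $\partial\Omega$ consist of disjoint simple closed curves, smooth or polygonal, of total length $L$. Let $b(A)$ be the number of components of $E\cap A$, and put
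\[
N(\omega)=b(H)-\mathbf 1(\omega\cap E\neq\emptyset)\ \ge0,\qquad I(\omega)=\int N(g\omega)\,dg .
\]
The relative heat trace of \cite{HSW} is the mean of $\sum_j\mathbf 1(\omega\cap E_j\ne\emptyset)-\mathbf 1(\omega\cap E\neq\emptyset)$, where the $E_j$ are the obstacles. In $N$ the obstacles have been replaced by the components of $E\cap H$.

\begin{proposition}\label{identity}
For all $t>0$ we have $D(t)=\Ex I(\omega)/4\pi t-\varepsilon(t)$, where $0\le\varepsilon(t)\le1/6$ and $\varepsilon(t)\le Ce^{-c(\diam\Omega)^2/t}$.
\end{proposition}

\begin{proof}
By the Feynman--Kac formula and rotation invariance,
\[
4\pi t\,Z_\Omega(t)=\Ex\int\big(\mathbf 1(g0\in E)-\mathbf 1(g\omega\cap E\ne\emptyset)\big)dg .
\]
From \eqref{kinematic} we get
\[
\int\big(e(E\cap gH)-\mathbf 1(g0\in E)\big)dg=\frac{LL_H}{2\pi}-\chi|H| .
\]
For bounded $\Omega$ this follows by applying \eqref{kinematic} to the part of $E$ in a large disc and subtracting the formula for the disc. Take expectations, use \eqref{means}, and add the two identities. Since $\Omega$ is connected, $e(E\cap gH)=b(gH)-\mathbf 1(\Omega\subset gH)$ for almost every $g$. Finally, the set of $g$ with $\Omega\subset gH$ has measure at most $|H|\mathbf 1(R\ge\diam\Omega)$.
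\end{proof}

\section{The structure of the remainder}

\begin{proposition}\label{below}
Let $\partial\Omega$ be smooth, $\rho<\min L_j$ and $40\rho<\diam\Omega$. Then $\Ex I(\omega)\ge c\,t\,\calE(\rho)$ with an absolute constant $c>0$.
\end{proposition}

\begin{proof}
A \emph{bay} of a line $\ell$ is an arc of $\partial\Omega$ that meets $\ell$ exactly in its two endpoints. Let $\mathcal B(r)$ be the integral over $\ell$ of the number of bays of length at most $r$. An arc that meets $\ell$ in $n$ points contains $(n-1)_+$ bays. Applying \eqref{crofton} to the arcs $\gamma([s,s+r])$ and integrating in $s$ gives $r\,\calE(r)\le\mathcal B(r)$.

Consider the loops with $R\le20\rho$ for which some $x\in\partial H$ has distance at least $\rho$ from $\omega$. They have a fixed positive probability, as they include all loops uniformly close to a path that runs along three sides of a square of side $10\rho$ and back. Extreme points of $H$ belong to $\omega$. Hence $x$ lies on an edge of $H$ which crosses the open disc $U$ of radius $\rho$ about $x$. Let $\ell$ be the line carrying this edge, and let $\omega',H'$ be the mirror images of $\omega,H$ in $\ell$.

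Move the whole figure by a generic $g$, which we suppress. We claim that
\begin{equation}\label{baycount}
\#\{\text{bays of $\ell$ contained in $U$}\}\le3\big(N(\omega)+N(\omega')\big).
\end{equation}
A bay and the segment joining its endpoints bound a closed Jordan region $J\subset U$. Call the bay \emph{inner} if $\Omega$ lies along it on the side of $J$, and \emph{outer} otherwise. Orient $\ell$, and let $p$ denote the left endpoint of a bay.

For an inner bay, $p$ is the left endpoint of a component of $\ell\cap\Omega$ lying between two points of $E\cap H\cap H'$. There are $b(H\cap H')-1$ such components, and at most two bays end at $p$. The set $H\cup H'$ has connected complement and is too small to contain $\Omega$. So $E\cap(H\cup H')$ has no holes, and additivity of the Euler characteristic gives
\[
b(H)+b(H')-b(H\cap H')=b(H\cup H')\ge1 .
\]
Therefore $b(H\cap H')-1\le N(\omega)+N(\omega')$, and there are at most $2(N(\omega)+N(\omega'))$ inner bays.

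Next take an outer bay on the same side of $\ell$ as $H$. The set $J\cap E\cap H$ is open and closed in $E\cap H$. Thus the component of $E\cap H$ through $p$ lies in $J$ and misses $\omega$. If two such bays give the same component, then each left endpoint lies in the base of the other bay, and the bays coincide. The number of components of $E\cap H$ missing $\omega$ is at most $N(\omega)$. The same argument applies on the side of $H'$, and \eqref{baycount} follows.

A bay of length at most $\rho/2$ lies in $U$ for all $x$ in an interval of $\ell$ of length $\rho$. Integration of \eqref{baycount} over $g$ therefore yields
\[
I(\omega)+I(\omega')\ge c\rho\,\mathcal B(\rho/2)\ge c'\rho^2\calE(\rho).
\]
It remains to note that $I$ is invariant under motions and the law of $\omega$ under reflections.
\end{proof}

\begin{proposition}\label{above}
Let $\partial\Omega$ be polygonal and $10r_0\le\min L_j$. Suppose any two boundary points at distance $d\le r_0$ are joined by a boundary arc of length at most $2d$. Then for $\rho\le r_0$
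\[
D(t)\le C\calE(\rho)+C(L/r_0)\,e^{-cr_0^2/t}.
\]
\end{proposition}

\begin{proof}
For a boundary arc $\Gamma$ let $n_\Gamma(g)$ be the number of components of $\Gamma\cap gH$. Let $A_\Gamma$ be the set of $g$ such that $gH$ meets $\Gamma$ but contains neither endpoint, while $g\omega$ misses $\Gamma$. We first show
\begin{equation}\label{arcbound}
\int\big((n_\Gamma-1)_++\mathbf 1_{A_\Gamma}\big)dg\le CL_H\exc\Gamma .
\end{equation}

Counting endpoints of components, \eqref{kinematic} gives $\int n_\Gamma\,dg=|H|+L_H|\Gamma|/\pi$. On the other hand, the translates of $H$ that meet $\Gamma$ have measure at least $|H|+lw$. Here $l$ is the length of the chord and $w$ is the width of $H$ orthogonal to it. To see this, join two points of $H$ lying on the two support lines parallel to the chord, and slice the plane in the direction of this segment. The segment is a longest slice of $H$, and $\Gamma$ meets every slicing line that meets the chord, so the bound follows from Fubini's theorem. The mean of $w$ over rotations is $L_H/\pi$. Subtracting gives $\int(n_\Gamma-1)_+dg\le L_H\exc\Gamma/\pi$.

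The components of $\partial H\setminus\omega$ are open segments. If $g\in A_\Gamma$, then $\Gamma$ enters $gH$ through one of them. It must leave through the same one, since otherwise it would separate the connected set $g\omega$. So this segment meets $\Gamma$, and its line meets $\Gamma$ at least twice. By \eqref{crofton}, for a segment of length $l'$ this happens on a set of measure at most $Cl'\exc\Gamma$. Summing over the segments proves \eqref{arcbound}.

Let $R\le r_0$. If $gH$ misses $\partial\Omega$ then $N(g\omega)=0$. Otherwise $gH$ contains some $\gamma(s_0)$, and $gH\cap\partial\Omega\subset\gamma([s_0-2R,s_0+2R])$. Every component of $E\cap gH$ contains a component of $\partial\Omega\cap gH$. It follows that $N(g\omega)\le(n_\Gamma-1)_++\mathbf 1_{A_\Gamma}$ for each arc $\Gamma=\gamma([s,s+8R])$ with $s_0-5R\le s\le s_0-3R$. Integrate over $s$ and $g$ to get
\[
2R\,I(\omega)\le CL_H(8R)^2\calE(8R),\qquad\text{so}\qquad I(\omega)\le CR^2\max(R/\rho,\rho/R)\,\calE(\rho).
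\]
For $R>r_0$ we use $I(\omega)\le LL_H/\pi+(h+1)|H|$. Now take expectations and apply Proposition \ref{identity}.
\end{proof}

The next lemma transfers these estimates to rough boundaries. Its point is that the approximating boundaries are no longer than the heat trace predicts.

\begin{lemma}\label{approx}
Let $\Omega$ be admissible and $\Lambda=\liminf_{t\to0}(-8\sqrt{\pi t}\,Z_\Omega(t))<\infty$. There are smooth admissible domains $\Omega_n\subset\Omega$ with the same $\chi$, such that each compact subset of $\Omega$ lies in $\Omega_n$ for large $n$, and the following holds. The lengths of the boundary curves converge to numbers $L_j>0$ with $\sum L_j\le\Lambda$. Their arclength parametrisations converge to closed $1$-Lipschitz curves $\gamma_j$ whose union is $\partial\Omega$.
\end{lemma}

\begin{proof}
Let $d=\dist(\cdot,E)$, let $V(r)=|\{0<d<r\}|$, and put $L_*=\liminf_{r\to0}V(r)/r$. We have $-4\pi t\,Z_\Omega(t)=\int_\Omega P(z)\,dz$, where $P(z)$ is the probability that $z+\omega$ meets $E$. With a fixed positive probability $\omega$ surrounds the disc of radius $2\rho$ about $0$ and has $R\le10\rho$. If $d(z)\le\rho$ and $\rho$ is small, such a loop meets $E$, because the components of $E$ are not points. Hence $L_*\le C\Lambda<\infty$.

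Mollify $d$ at a scale $\eta\ll r$. The result $d_\eta$ has $|\nabla d_\eta|\le1$. By Sard's theorem and the coarea formula it has a regular value $v\in(2\eta,r)$ whose level set has length at most $V(r+\eta)/(r-2\eta)$. Take the component of $\{d_\eta>v\}$ containing a fixed base point, and fill in those complementary components that do not meet $E$. Along a suitable sequence $r\to0$ we obtain domains $\Omega_n$ that exhaust $\Omega$, with boundary length at most $L_*+o(1)$.

A compact connected subset of $\Omega$ separates the components of $E$ from each other. So for large $n$ there is exactly one boundary curve for each component of $E$, and its length is bounded below. The Arzel\`a--Ascoli theorem gives the curves $\gamma_j$. They lie in $\partial\Omega$ and cover it, since $\Omega_n$ exhausts $\Omega$.

It remains to prove $L_*\le\Lambda$. For this step reparametrise the $\gamma_j$ by their own arclength. Fix a small $\eta>0$. Put $\phi(x)=(e^{-(x+2\eta)^2}-2\eta^2)_+$ for $x\ge0$, and let its support be $[0,M]$. Choose $M'\ge4(M+1)$ with $\mathbb P(R>M'\rho/2)\le\eta^2$. Call a parameter $s$ \emph{good} if
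\[
|\gamma'(s)|=1\quad\text{and}\quad|\gamma(s+u)-\gamma(s)-u\gamma'(s)|\le\eta\rho\quad\text{for }|u|\le M'\rho .
\]
Since $\gamma$ is differentiable almost everywhere, the remaining parameters have measure $o(1)$ as $\rho\to0$. Those at distance more than $\eta\rho$ from all good ones are therefore covered by $o(1/\rho)$ intervals of length $2\eta\rho$. Consequently all $z\in\Omega$ with $d(z)\le M\rho$, outside a set of area $o(\rho)$, lie within $d(z)+\eta\rho$ of some $\gamma(s)$ with $s$ good.

For such $z$ consider the strip of half-width $\eta\rho$ about the tangent line at $\gamma(s)$. A loop $z+\omega$ with $R\le M'\rho/2$ that reaches both sides of the strip must cross the curve. It reaches the far side with probability at least $e^{-(d(z)/\rho+2\eta)^2}$, and the near side with probability at least $1-\eta^2$. Hence $P(z)\ge\phi(d(z)/\rho)$. As $\phi$ is decreasing,
\[
\int_\Omega P\,dz\ge-\int_0^M V(x\rho)\,\phi'(x)\,dx-o(\rho)\ge L_*\rho\int_0^M\phi\,dx-o(\rho).
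\]
Finally $\int\phi\to\sqrt\pi/2$ as $\eta\to0$, which gives $\Lambda\ge L_*$.
\end{proof}

\section{Layer potentials}

In this section $\Sigma$ is a finite union of disjoint smooth Jordan curves of total length $L$. We write $\gamma'=e^{i\theta}$ and $k=\theta'$. If $\Sigma=\partial\Omega$, we orient it with $\Omega$ on the left, so that $\int k\,ds=2\pi\chi$. The spectral parameter $\mu$ is large and lies in a sector $|\arg\mu|\le\frac\pi2-\epsilon$. Constants may depend on $\epsilon$, on the lengths and chord-arc constants of the curves, on the distances between them, and on the norm of $k$ that is named. They do not depend on higher norms.

Let $G(|z-z'|)$ be the kernel of $(\Delta_0+\mu^2)^{-1}$. Its properties are collected in Appendix \ref{app}. Let $Q$ and $K$ be the single and double layer operators on $\Sigma$, the latter formed with the normal $n$ pointing to the right. Put $\dot Q=-\partial Q/\partial(\mu^2)$. We denote by $W_\Omega(\mu)$ and $W_\Sigma(\mu)$ the Laplace transforms of $Z_\Omega$ and $Z_\Sigma$ at $\mu^2$. They are traces of resolvent differences.

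\begin{lemma}\label{traces}
We have $W_\Sigma=-\Tr(\dot QQ^{-1})$. If $\Sigma=\partial\Omega$, then $W_\Omega=\frac12W_\Sigma-\Tr(K\dot QQ^{-1})$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the single layer potential. By \cite[Sections 2 and 4]{HSW}, the resolvent difference of $\Delta$ and $\Delta_0$ is $-\mathcal SQ^{-1}\mathcal S^{\mathtt t}$, one has $\mathcal S^{\mathtt t}\mathcal S=\dot Q$, and the Dirichlet-to-Neumann map of $\Omega$ is $\mathcal N=Q^{-1}(\frac12+K)$. Cyclicity of the trace gives the first formula. It also gives $W_\Omega=-\Tr(\mathcal S^{\mathtt t}\mathbf 1_\Omega\mathcal SQ^{-1})$.

The function $\dot G=-\partial G/\partial(\mu^2)$ satisfies $(\Delta_0+\mu^2)\dot G=G$. Green's formula in $\Omega$ therefore shows that $\mathcal S^{\mathtt t}\mathbf 1_\Omega\mathcal SQ^{-1}=\dot Q\mathcal N-\dot K$, where $\dot K$ has kernel $\partial_{n'}\dot G$. The operator $\dot K$ is trace-class and its continuous kernel vanishes on the diagonal. Hence $W_\Omega=-\Tr(\dot Q\mathcal N)$.
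\end{proof}

Let $\tQ$ be the Fourier multiplier $\frac12(\xi^2+\mu^2)^{-1/2}$ on each curve. Its kernel is the periodisation of $G(|s-s'|)$, so $\tQ$ is the single layer operator of the straightened boundary. We set
\[
T=Q-\tQ,\qquad B=T\tQ^{-1},\qquad \Xi(\mu)=\log\det(Q\tQ^{-1})=\log\det(1+B).
\]
For smooth curves $B$ has order at most $-2$ and is trace-class.

Write $s'=s+u$ and $\vartheta=|\int_s^{s'}|k||$, and fix a small $r_0$ with $r_0\|k\|_{L^2}^2\le1$. For $|u|\le r_0$ the squared chord is $u^2(1-a)$, where
\begin{equation}\label{defa}
u^2a=\int_s^{s'}\!\!\int_s^{s'}\big(1-\cos(\theta(v)-\theta(v'))\big)\,dv\,dv',\qquad 0\le a\le\tfrac12\vartheta^2\le\tfrac12 .
\end{equation}
In this region the kernels are
\begin{align}
T(s,s')&=G(|u|\sqrt{1-a})-G(|u|),\label{kerT}\\
K(s,s')&=\frac{G'(|u|\sqrt{1-a})}{|u|\sqrt{1-a}}\int_s^{s'}\sin(\theta(s')-\theta(v))\,dv .\label{kerK}
\end{align}
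We have left out the periodisation terms. These, and the kernels for $|u|\ge r_0$ or between different curves, are $O(e^{-c|\mu|})$. For $T$ the same holds after two derivatives in $s'$, in the $L^2$ norm. Such terms are absorbed in all the errors below.

Put $\Theta_p=\iint_{|u|\le r_0}\vartheta^pu^{-2}e^{-c|\mu u|}\,du\,ds$, and suppose $k\in L^q$ with $2\le q\le4$. Then $\|\vartheta\|_{L^q(ds)}\le C|u|$ and $\sup_s\vartheta\le C|u|^{1-1/q}$. Together with the Cauchy--Schwarz inequality this gives
\begin{equation}\label{thetas}
\Theta_2=O(|\mu|^{-1}),\qquad\Theta_4=O(|\mu|^{-4+4/q}),\qquad\Theta_3=O(|\mu|^{-5/2+2/q}).
\end{equation}
From \eqref{defa} we have $|u\,\partial_{s'}a|\le C\vartheta^2$. Hence \eqref{Gbounds} implies
\[
|T|+|u\,\partial_{s'}T|\le C\vartheta^2e^{-c|\mu u|},\qquad|K|\le C\vartheta|u|^{-1}e^{-c|\mu u|}.
\]
The symbol of $\tQ^{-1}$ is $O(|\xi|+|\mu|)$. The Hilbert--Schmidt norms therefore satisfy
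\begin{equation}\label{hs}
\|B\|_{\HS}^2=O(|\mu|^{-4+4/q}),\qquad\|K\|_{\HS}^2=O(|\mu|^{-1}).
\end{equation}

\section{The relative determinant}

The part of $\Xi$ that is quadratic in the curvature will turn out to be
\[
\Xi_2(\mu)=-4\sum_\xi|\hat k(\xi)|^2\int_0^\infty u^2G'(u)^2\sigma(u\xi)\,du,\qquad
\sigma(y)=\frac13\int_0^1(1-w)^3\cos(wy)\,dw .
\]
For real $\mu$ a change of variables gives
\begin{equation}\label{cosine}
\Xi_2(\mu)=-\frac1\mu\sum_\xi|\hat k(\xi)|^2\int_0^\infty\cos(v\xi/\mu)\,d\nu(v).
\end{equation}
Here $\nu$ is a fixed positive measure with a density and with all moments finite. Its mass is $1/128$, by \eqref{integrals}. Put $S(\mu)=\sum\min(\xi^2/|\mu|^2,1)|\hat k(\xi)|^2$. Then
\begin{equation}\label{sign}
\mu\,\Xi_2(\mu)+\tfrac1{128}\|k\|_{L^2}^2\asymp S(\mu)\qquad\text{for real }\mu .
\end{equation}
By \eqref{Gbounds} the left hand side is $O(S(\mu))$ throughout the sector.

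\begin{proposition}\label{second}
Let $\Sigma$ consist of disjoint Jordan curves with $k\in L^q$, $2\le q\le4$. Then
\begin{align}
W_\Sigma(\mu)&=-\frac L{4\mu}+\frac{\Xi_2'(\mu)}{2\mu}+O(|\mu|^{-6+4/q}),\label{WS}\\
W_\Omega(\mu)&=-\frac L{8\mu}+\frac\chi{6\mu^2}+\frac{\Xi_2'(\mu)}{4\mu}+O(|\mu|^{-9/2+2/q})\quad\text{if }\Sigma=\partial\Omega .\label{WO}
\end{align}
\end{proposition}

\begin{proof}
First let $\Sigma$ be smooth. Differentiating $Q=(1+B)\tQ$ gives
\begin{equation}\label{QQ}
\dot QQ^{-1}=(1+B)M(1+B)^{-1}+\dot B(1+B)^{-1},\qquad M=\tfrac12(\xi^2+\mu^2)^{-1}.
\end{equation}
Up to exponentially small terms, $M$ has kernel $e^{-\mu|u|}/4\mu$ and trace $L/4\mu$. By Lemma \ref{traces},
\begin{equation}\label{WXi}
W_\Sigma=-\frac L{4\mu}+\frac{\Xi'(\mu)}{2\mu}+O(e^{-c|\mu|}).
\end{equation}

We have $\Xi=\Tr B+O(\|B\|_{\HS}^2)$. Off the diagonal $\tQ^{-1}$ has kernel $4G'(|u|)/|u|$. No contact term arises in $\Tr B$, because $T$ vanishes to second order on the diagonal. Up to errors $O(\vartheta^4e^{-c|\mu u|})$,
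\[
T=-\tfrac12|u|G'(|u|)\,a_2,\qquad a_2=\frac1{2u^2}\int_s^{s'}\!\!\int_s^{s'}(\theta(v)-\theta(v'))^2\,dv\,dv' .
\]
Plancherel's theorem gives
\[
\int a_2\,ds=u^2\sum_\xi|\hat k(\xi)|^2\int_0^1(1-v)v^2\sinc^2(vu\xi/2)\,dv=u^2\sum_\xi\sigma(u\xi)|\hat k(\xi)|^2 .
\]
Hence $\Xi=\Xi_2+O(|\mu|^{-4+4/q})$ by \eqref{thetas} and \eqref{hs}. Cauchy's estimates in a slightly larger sector allow us to differentiate, and \eqref{WS} follows.

Next, \eqref{QQ} shows that $\|\dot QQ^{-1}-M\|_{\HS}=O(|\mu|^{-4+2/q})$. So $\Tr(K\dot QQ^{-1})=\Tr(KM)+O(|\mu|^{-9/2+2/q})$. Linearising \eqref{kerK} in $\theta$ changes $\Tr(KM)$ by $O(|\mu|^{-2}\Theta_3)$, which is of the same order. Since
\[
\int\!\!\int_s^{s+u}(\theta(s+u)-\theta(v))\,dv\,ds=\frac{u^2}2\int k\,ds=\pi\chi u^2,
\]
the linear part is $\frac{\pi\chi}{2\mu}\int_0^\infty uG'(u)e^{-\mu u}du=-\chi/6\mu^2$, by \eqref{integrals}. This proves \eqref{WO}.

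For general $\Sigma$ we mollify $\theta$. We restore the closing condition $\int e^{i\theta}ds=0$ by adding small multiples of two fixed smooth functions, which the implicit function theorem permits. The new curves converge in $C^1$, and their curvatures converge in $L^q$. A Brownian loop that touches a $C^1$ curve almost surely crosses it, so the heat traces converge. They are uniformly $O(1+t^{-1/2})$ by Proposition \ref{identity}. Thus the Laplace transforms converge for real $\mu$. The estimates are uniform, so by Vitali's theorem the limits extend to the sector and satisfy the same estimates.
\end{proof}

\begin{proposition}\label{all}
Let $k\in H^m$ with $m\ge1$. There are holomorphic functions $\Xi_4,\Xi_6,\dots$ such that for every $J$
\begin{equation}\label{full}
W_\Sigma(\mu)=-\frac L{4\mu}+\frac1{2\mu}\sum_{n<J,\ n\text{ even}}\Xi_n'(\mu)+O(|\mu|^{-1-J}).
\end{equation}
For every even $n\ge2$ there are constants $c_{n,i}$ with
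\begin{equation}\label{each}
\Xi_n(\mu)=\sum_{i=0}^{m-1}c_{n,i}\,\mu^{1-n-2i}+O(|\mu|^{1-n-2m}).
\end{equation}
\end{proposition}

\begin{proof}
Again let $\Sigma$ be smooth at first. The constants in \eqref{full} will involve only $\|k\|_{L^\infty}$. Since $\tQ^{-1}=4(\mu^2-\partial^2)\tQ$, we have $B=\beta\tQ$, where $\beta$ has kernel $4(\mu^2-\partial_{s'}^2)T$. From \eqref{defa},
\[
\partial_{s'}(u^2a)=2\int_s^{s'}\big(1-\cos(\theta(s')-\theta(v))\big)dv,\qquad
\partial_{s'}^2(u^2a)=2k(s')\int_s^{s'}\sin(\theta(s')-\theta(v))\,dv .
\]
Write each difference of angles as an integral of $k$. Then $a$, $u\,\partial_{s'}a$ and $u^2\partial_{s'}^2a$ become power series in $k$ with terms of even degree $n\ge2$. The term of degree $n$ is the integral of $\prod_{i=1}^nk(s+v_i)$ against a measure on $[0,u]^n$ of total variation $O(|u|^n)$, and this measure is independent of $s$ and $k$.

The Taylor coefficients of \eqref{kerT} with respect to $a$ are combinations of the functions $|u|^jG^{(j)}(|u|)$ with $j\ge1$. By \eqref{Gbounds} we conclude that
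\[
\beta(s,s+u)=\sum_{n<J}\beta_n(s,s+u)+O(|u|^{J-2}e^{-c|\mu u|})\qquad(J\ge2).
\]
Each $\beta_n$ has the form just described, with total variation $O(|u|^{n-2}e^{-c|\mu u|})$, and is defined for all real $u$.

By \eqref{hs} we may truncate the series $\Xi=\sum_{p\ge1}\frac{(-1)^{p+1}}p\Tr B^p$ with an error of arbitrarily high order. Up to exponentially small terms,
\[
\Tr B^p=\int\prod_{i=1}^p\beta(s_i,s_i')\,G(|s_i'-s_{i+1}|),\qquad s_{p+1}=s_1 .
\]
We insert the expansion of $\beta$. At the cost of another exponentially small error we let $s_1$ run over a period and all other variables over $\R$. Let $\Xi_n$ be the sum of the terms of degree $n$. For $n=2$ this is the function defined above. Rescaling all differences of the variables by $|\mu|$ gives $\Xi=\sum_{n<J}\Xi_n+O(|\mu|^{1-J})$ and
\[
\Xi_n(\mu)=|\mu|^{1-n}\int_{\R^n}\Phi_n(v/|\mu|)\,d\nu_n(v),\qquad\Phi_n(v)=\int\prod_{i=1}^nk(s+v_i)\,ds .
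\]
The complex measure $\nu_n$ depends only on $\arg\mu$, and its moments are finite, uniformly in the sector. It is even, since the construction is symmetric under reversal of $s$. Now \eqref{full} follows from \eqref{WXi}. It extends to $k\in H^1$ by the approximation used in Proposition \ref{second}.

By Lemma \ref{corr} we may replace $\Phi_n(v)$ by its Taylor polynomial of degree $2m-1$, with error $O(|v|^{2m})$. The odd terms integrate to zero. This gives an expansion in the powers $|\mu|^{1-n-2i}$, with coefficients depending on $\arg\mu$. Inductively, each term is a locally uniform limit of rescaled holomorphic functions. It is therefore a constant multiple of $\mu^{1-n-2i}$.
\end{proof}

\section{Proofs of main theorems}

\begin{proof}[Proof of Theorem \ref{lower}]
If $\Lambda=\infty$ there is nothing to prove. Otherwise take $\Omega_n$ and $\gamma_j$ from Lemma \ref{approx}, and let $L=\sum L_j$. Since $p_{\Omega_n}\le p_\Omega$, we have $\limsup Z_{\Omega_n}(t)\le Z_\Omega(t)$. Propositions \ref{identity} and \ref{below} then give, for small $t$,
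\begin{equation}\label{limitineq}
D(t)\ge c\,\calE(\sqrt t)-Ce^{-c(\diam\Omega)^2/t}.
\end{equation}
In particular $\limsup(-8\sqrt{\pi t}Z_\Omega(t))\le L\le\Lambda$. So the limit exists and equals $L$.

Thus $rD(r^2)\to0$, while $r\,\calE(r)\to L-\int|\gamma'|\,ds$. By \eqref{limitineq} the curves have unit speed. Hence $\calE(r)/r$ is bounded below, and the exponential term can be absorbed.

Let $\Omega$ be of Jordan type. If $L<\infty$, each $\gamma_j$ covers one boundary curve, so the boundary has length at most $L$. Conversely, suppose the boundary is rectifiable. For each curve take a Riemann map of the side that contains $\Omega$. Its level curves are smooth, and their lengths converge to the length of the curve \cite[Section 6.3]{Po}. Proposition \ref{identity}, applied to the resulting exhaustion, shows that $L$ is at most the length of the boundary. So the two are equal, and each $\gamma_j$ traverses its curve exactly once.
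\end{proof}

\begin{proof}[Proof of Theorem \ref{twosided}]
Suppose $\calE(r)\to0$. The excess $\exc$ is monotone under inclusion of arcs. Averaging over the arcs of length $2r$ that contain a given arc of length $r$ gives
\begin{equation}\label{chordarc}
|\gamma(s+r)-\gamma(s)|\ge\big(1-4\calE(2r)\big)\,r .
\end{equation}
Inscribe polygons whose vertices are equally spaced in $s$. By \eqref{chordarc}, adjacent edges meet at small angles, and short polygonal arcs are only slightly longer than their chords. The curves are simple and disjoint. So for fine mesh the polygons are simple and disjoint too, and they satisfy the hypothesis of Proposition \ref{above} with a fixed $r_0$.

Their lengths and arc--chord defects converge to those of $\partial\Omega$. Every compact subset of $\Omega$ eventually lies in the polygonal domain $\Omega_n$, so $Z_\Omega(t)\le\liminf Z_{\Omega_n}(t)$. Hence $D(t)\le C\calE(\sqrt t)$ for small $t$. The reverse inequality is Theorem \ref{lower}.

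Each of the three conditions on $D_a$ forces $L<\infty$ and $a=-L/8\sqrt\pi$, so that $D_a=D$. By \eqref{fourier}, the integral $\int_0^1\calE(r)\,dr/r$ is finite exactly when $\gamma'\in H^{1/2}$, and $\calE(r)=O(r)$ exactly when $\gamma'\in H^1$. In both cases $\calE(r)\to0$. The three equivalences follow.
\end{proof}

In the next two proofs we pass from $W$ back to $Z$ by the inversion formula $Z(t)=\frac1{2\pi i}\int e^{tz}W(\sqrt z)\,dz$. The contour is the boundary of $\{|z|\ge1/t,\ |\arg z|\le3\pi/4\}$. It turns an error $O(|\mu|^{-2\alpha-2})$ into $O(t^\alpha)$, and likewise with $o$ in place of $O$.

\begin{proof}[Proof of Theorem \ref{besov}]
If $k\in L^2$ then $S(\mu)\to0$. So \eqref{WO} with $q=2$ gives
\[
W_\Omega=-\frac L{8\mu}+\frac\chi{6\mu^2}+\frac{\|k\|_{L^2}^2}{512\mu^3}+o(|\mu|^{-3}),
\]
and the first statement follows. The condition $k\in B^{1/2}_{2,\infty}$ is equivalent to $S(\mu)=O(|\mu|^{-1})$, and it implies $k\in L^4$. In that case \eqref{WO} with $q=4$ improves the error to $O(|\mu|^{-4})$, which gives the expansion of $Z_\Omega$.

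Conversely, assume that expansion. Theorem \ref{twosided} gives $k\in L^2$. Suppose $k\in L^q$ with $2\le q\le4$. Compare \eqref{WO} with the Laplace transform of the expansion, and integrate from $\mu=+\infty$. This shows that $\mu\,\Xi_2(\mu)$ equals a constant plus $O(\mu^{-3/2+2/q})$. By \eqref{sign},
\[
S(\mu)=O(\mu^{-3/2+2/q}),\qquad\text{so}\qquad k\in H^s\quad\text{for }s<\tfrac34-\tfrac1q .
\]
Taking $q=2$ gives $k\in H^{1/6}\subset L^3$. Taking $q=3$ gives $k\in H^{1/4}\subset L^4$. Finally $q=4$ gives $S(\mu)=O(\mu^{-1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
The Euler characteristics of the $\Omega_i$ add up to zero, since each curve is the outer boundary of one bounded component and bounds one hole. So if $\Sigma$ has finite length $L$, then $Z_\Sigma+L/4\sqrt{\pi t}$ is the sum of the remainders $D$ of the $\Omega_i$. Sufficiency for $m=0$ now follows from Theorem \ref{twosided}. For $m\ge1$ it follows from Proposition \ref{all}.

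Assume the expansion. All summands in the formula for $Z_\Sigma$ are non-positive, so $|\Sigma|=0$ and each $Z_{\Omega_i}$ is $O(t^{-1/2})$. By Theorem \ref{lower}, $\Sigma$ is rectifiable and $\calE(r)=O(r)$. Thus $k\in L^2$, which settles the case $m=0$.

Let $m\ge1$. Integrating \eqref{WS} as in the previous proof gives $S(\mu)=O(\mu^{-3+4/q})$ whenever $k\in L^q$, $2\le q\le4$. With $q=2$ we find $k\in L^4$. With $q=4$ we then find $S(\mu)=O(\mu^{-2})$, that is, $k\in H^1$.

Now suppose $k\in H^j$ with $1\le j<m$. By hypothesis and \eqref{full}, the sum $\sum_{n<2j+4}\Xi_n$ is an odd polynomial in $1/\mu$ plus $O(\mu^{-2j-3})$. By \eqref{each} the same is true of each $\Xi_n$ with $n\ge4$. Hence $\mu\,\Xi_2$ is an even polynomial in $1/\mu$ plus $O(\mu^{-2j-2})$.

Subtract from the cosine in \eqref{cosine} its Taylor polynomial of degree $2j$, and call the difference $\varrho_j$. The sum
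\[
\sum_\xi|\hat k(\xi)|^2\int_0^\infty\varrho_j(v\xi/\mu)\,d\nu(v)
\]
is $o(\mu^{-2j})$, because $k\in H^j$. It is also an even polynomial in $1/\mu$ plus $O(\mu^{-2j-2})$. It is therefore $O(\mu^{-2j-2})$. The function $\varrho_j$ has constant sign, and $|\varrho_j(y)|\sim y^{2j+2}/(2j+2)!$ at zero. Fatou's lemma gives $\sum\xi^{2j+2}|\hat k(\xi)|^2<\infty$. So $k\in H^{j+1}$, and by induction $k\in H^m$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{drum} and \ref{obstacle}]
In Corollary \ref{drum} we have $Z_\Omega=Z_{\Omega_0}$. By \eqref{kac} and Theorem \ref{lower},
\[
c\,\calE(\sqrt t)\le D(t)=\frac{\chi(\Omega_0)-\chi(\Omega)}6+O(\sqrt t).
\]
Since $\chi(\Omega)\ge\chi(\Omega_0)$, the two are equal and $\calE(r)=O(r)$. Thus $k\in L^2$ by \eqref{fourier}. The last assertion follows from Theorem \ref{besov}. Corollary \ref{obstacle} follows by applying Theorem \ref{smooth} for every $m$.
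\end{proof}

\appendix
\section{Estimates for the resolvent kernel and for correlation functions}\label{app}

The free kernel is $G(u)=\mathrm K_0(\mu u)/2\pi$. It is an integrable function of $\mu u$, and $G(|u|)$ has Fourier transform $\frac12(\xi^2+\mu^2)^{-1/2}$ on the line. The asymptotics of Bessel functions \cite[Chapter 10]{Ol} give, in the sector,
\begin{equation}\label{Gbounds}
|G(u)|\le C\big(1+|\log|\mu u||\big)e^{-c|\mu|u},\qquad|u^jG^{(j)}(u)|\le C_je^{-c|\mu|u}\quad(j\ge1).
\end{equation}
Bessel's equation reads $\mu^2G-G''=G'/u$. Together with $\tQ^{-1}=4(\mu^2-\partial^2)\tQ$, it identifies the kernel of $\tQ^{-1}$. We also used $G'(u)=-\mu\mathrm K_1(\mu u)/2\pi$ and the classical integrals
\begin{equation}\label{integrals}
\int_0^\infty x\,\mathrm K_1(x)e^{-x}dx=\frac23,\qquad\int_0^\infty x^2\mathrm K_1(x)^2dx=\frac{3\pi^2}{32}.
\end{equation}

\begin{lemma}\label{corr}
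Let $k\in H^m$ be periodic, with $m\ge1$. Then $\Phi_n(v)=\int\prod_{i=1}^nk(s+v_i)\,ds$ has bounded continuous derivatives up to order $2m$.
\end{lemma}

\begin{proof}
For smooth $k$ such a derivative has the form $\int\prod k^{(a_i)}(s+v_i)\,ds$ with $\sum a_i\le2m$. After integration by parts we may assume that all $a_i\le m$. At most two of them equal $m$. We estimate those factors in $L^2$ and the others in $L^\infty$, which gives the bound $C\|k\|_{H^m}^n$. The estimate is multilinear, so the claim follows by density.
\end{proof}

\end{document}
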